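# Torus actions, semisimple quantum cohomology and the Virasoro conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a torus act on a smooth complex projective variety $X$. We prove that the generic non-equivariant big quantum cohomology of $X$ is, after extension of scalars, the product of those of the fixed components. In particular it is semisimple whenever the fixed points are isolated. We prove that the Virasoro conjecture, in all genera, holds for $X$ if and only if it holds for every fixed component. We also prove that it holds for a blow-up if and only if it holds for the original variety and the centre. It is therefore a birationally invariant property of threefolds.

## 1. Introduction

Cheong, Choe and Hitching [CCH] count maximal Lagrangian subbundles with two tools. One is the Hecke transform, which acts invertibly on quantum cohomology. The other is a Vafa–Intriligator formula, which exists because the quantum cohomology of the Lagrangian Grassmannian is semisimple. We show that the first phenomenon forces the second, in big quantum cohomology, for every variety with isolated torus-fixed points. The method also controls all genera for arbitrary fixed loci.

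All varieties are smooth, connected and projective over $\mathbb C$. Curve classes are taken modulo torsion. For a variety $Y$, let $\tau$ be the general even cohomology class. The structure constants of the big quantum product lie in the domain of series
$$\sum_\beta Q^\beta e^{\beta\cdot\tau}p_\beta(\tau),\qquad \beta\text{ effective},\quad p_\beta\text{ polynomial}.$$
Let $K_Y$ be its fraction field, and let $QH(Y)$ be the even big quantum cohomology algebra over $K_Y$. Write $\mathrm{Vir}(Y)$ for the Virasoro conjecture of Eguchi–Hori–Xiong and Katz for $Y$, in all genera and with all insertions, including odd ones.

### Previous results

Semisimplicity of $QH$ is known for toric varieties [I1], (co)minuscule varieties [CMP] and coadjoint varieties [PS]. In October 2026, Li, Liu, Yu and Zhang [LLYZ] proved it for all $G/P$, using mirror symmetry. For GKM varieties, Milanov [Mi] proved convergence of the quantum product. Genus-zero decomposition theorems are known for projective bundles [IK] and blow-ups [I3].

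The Virasoro conjecture is known for a point (Witten–Kontsevich), curves [OP], Calabi–Yau manifolds [Ge], and varieties with semisimple quantum cohomology [Gi1, T1]. Coates, Givental and Tseng [CGT] proved that it holds for a toric bundle built from a sum of line bundles if and only if it holds for the base. Recent preprints treat products with a semisimple factor [N] and complete intersections [O].

### New results

In Theorems A and B, an algebraic torus acts on $X$ with fixed components $F_j$. Nothing is assumed about positivity, normal bundles or one-dimensional orbits.

**Theorem A.** *There are a field $\Omega$ and embeddings $K_X\to\Omega$, $K_{F_j}\to\Omega$ over $\mathbb C$ such that*
$$QH(X)\otimes_{K_X}\Omega\;\cong\;\prod_j QH(F_j)\otimes_{K_{F_j}}\Omega .$$
*Hence $QH(X)$ is semisimple if and only if every $QH(F_j)$ is. In particular, $QH(X)$ is semisimple if the fixed locus is finite.*

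The last statement covers all GKM varieties, smooth projective spherical varieties, smooth Schubert varieties, and Hilbert schemes of points on toric surfaces.

**Theorem B.** *$\mathrm{Vir}(X)$ holds if and only if $\mathrm{Vir}(F_j)$ holds for every $j$.*

**Theorem C.** *Let $Y'\subset Y$ be a smooth subvariety of codimension at least two. Then $\mathrm{Vir}(\mathrm{Bl}_{Y'}Y)$ holds if and only if both $\mathrm{Vir}(Y)$ and $\mathrm{Vir}(Y')$ hold.*

**Corollary D.**

1. *In dimension at most three, $\mathrm{Vir}$ is birationally invariant. It holds for every threefold birational to $C\times\mathbb P^2$, with $C$ a curve, and so for every rational threefold.*
2. *If $\mathrm{Vir}$ holds for all rational varieties, it holds for all varieties.*
3. *$\mathrm{Vir}(\mathcal E/P)$ holds for every principal bundle $\mathcal E$ on a curve, with connected reductive group $G$, and every parabolic $P\subset G$.*

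Part 3 includes the Lagrangian Grassmann bundles whose sections are counted in [CCH]. We make no claim about convergence or exceptional collections.

### Method and credit

The equivariant form of the Hecke transform is the shift operator $\mathbb S$. It was developed by Seidel, Okounkov–Pandharipande and Braverman–Maulik–Okounkov, and for big quantum cohomology by Iritani [I2]. It shifts the equivariant parameter $\lambda$ by $z$, so its logarithm is a connection in the $\lambda$-direction. We show that this connection has no pole at $\lambda=0$. Information obtained by localization can therefore be carried to the non-equivariant theory and back.

The view of the Seidel element as conjugate to $\lambda$ appears in [T2]. Section 3 extends the localization argument of [Gi1, CGT], and Section 8 uses the auxiliary variety of [I3]. I also recall, but have not been able to consult, a 2026 OpenAI preprint on Virasoro constraints for projective bundles that uses spectral projectors of a shift operator on a master space. I claim no priority for that case or that device.

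## 2. Setting and quoted results

### 2.1. Notation

A general one-parameter subgroup has the same fixed locus as the torus, so we take $T=\mathbb C^*$. Let $F=\bigsqcup F_j$, with normal bundle $N$. Write the equivariant Chern roots of $N$ as $x=w\lambda+\rho$, where $w\ne0$ is the weight. Let $m_j$ be the sum of the weights on $F_j$, with multiplicity. Koszul signs are understood, and all operators are even.

Choose a Hodge-homogeneous $\mathbb C[\lambda]$-basis $\{\phi_a\}$ of $H_T^*(X)$ that contains $1$ and has constant Gram matrix. To obtain it, lift a homogeneous basis of $H^*(X)$. The Gram matrix is then $\eta_0(1+n)$ with $n$ nilpotent and self-adjoint, and we apply $(1+n)^{-1/2}$.

Let $H$ be the complex span of this basis. Put $\tau=\sum\tau^a\phi_a$, summing over the even $\phi_a$, and $\partial_a=\partial/\partial\tau^a$. Set
$$A=\mathbb C[\lambda][[Q,\tau]],\quad K=\operatorname{Frac}A,\quad \mathbb F=\mathbb C(\lambda^{1/2},\log\lambda),\quad B=\mathbb F[[Q,\tau]].$$

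Restriction identifies $H\otimes\mathbb F$ with $H^*(F)\otimes\mathbb F$. The pairing becomes $\eta(\alpha,\alpha')=\int_F\alpha\alpha'/e_T(N)$. The *twisted theory* is the Gromov–Witten theory of $F$ twisted by $1/e_T(R\pi_*f^*N)$. Curve classes of $F$ are pushed forward to $X$.

### 2.2. Symmetries

We use Givental's formalism [Gi1]. The space $H((z))$ has the symplectic form $\operatorname{Res}\eta(f(-z),g(z))\,dz$. Let $\mathsf X$ be an infinitesimally symplectic operator that lowers $z$-adic order by a bounded amount, the bound being allowed to depend on the monomial in $Q,\tau$. Its quantization $\widehat{\mathsf X}$ is a differential operator of order at most two in the coefficients of $q(z)=t(z)-z1$.

We also allow $\partial_\lambda+\mathsf X$, written in a frame with constant Gram matrix. Its quantization is $\partial_\lambda+\widehat{\mathsf X}$, which is independent of the frame by the chain rule. Quantization preserves brackets up to *constants*, meaning terms independent of $t$.

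Call $\mathsf X$ a *symmetry* of a potential $Z=\exp\sum_g\hbar^{g-1}\mathcal F_g(t)$ if $Z^{-1}\widehat{\mathsf X}Z$ is constant. The bracket relation gives the usual covariance principle (compare [CGT, §1.5]):

> Suppose $Z'=\text{const}\cdot\widehat{\mathsf M}Z$, where $\mathsf M(z)$ is symplectic and congruent to $1$ modulo the formal variables. Then $\mathsf X$ is a symmetry of $Z$ if and only if $\mathsf M\mathsf X\mathsf M^{-1}$ is a symmetry of $Z'$.

For a variety $Y$, let $\mu$ act on $H^{p,q}(Y)$ by $p-\frac12\dim Y$, and put
$$l_0=z\partial_z+\tfrac12+\mu+c_1(Y)/z,\qquad l_k=z^{-1}(zl_0)^{k+1}\quad(k\ge-1).$$
Then $\mathrm{Vir}(Y)$ says that every $l_k$ is a symmetry of the total descendant potential $\mathcal D_Y$. This is equivalent to the usual equations $L_k\mathcal D_Y=0$. Indeed, the normalized quantizations $L_k$ span a perfect Lie algebra [CGT, §1.4], so they kill any common eigenvector.

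### 2.3. Descendants and ancestors

The facts in this subsection are from [KM], [CG, Appendix 2] and [Gi2]. Write $\eta^{-1}=\sum e_i\otimes e^i$. Let $\langle\!\langle\cdots\rangle\!\rangle_t$ denote genus-zero correlators, summed over degrees and over any number of further insertions $t(\psi)$. Put
$$J_t=-z+t(z)+\sum e_i\Big\langle\!\Big\langle\frac{e^i}{-z-\psi}\Big\rangle\!\Big\rangle_t,$$
$$I_t\alpha=\alpha(z)+\sum e_i\Big\langle\!\Big\langle\frac{e^i}{-z-\psi},\alpha(\psi)\Big\rangle\!\Big\rangle_t,$$
$$W_t=\sum e_i\otimes e_k\Big\langle\!\Big\langle\frac{e^i}{-z-\psi},\frac{e^k}{-z'-\psi}\Big\rangle\!\Big\rangle_t .$$
Define $S(\tau)$ by $S(\tau)^{-1}\alpha=I_\tau\alpha$ for $\alpha$ independent of $z$. It is symplectic, and
$$S\partial_aS^{-1}=\nabla_a:=\partial_a-z^{-1}\phi_a\star,\qquad J_\tau=-zS^{-1}1,$$
$$\eta^{-1}-(z+z')W_\tau=\big(S(z)^{-1}\otimes S(z')^{-1}\big)\eta^{-1}.\tag{1}$$
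These identities hold in the ordinary, twisted and equivariant theories.

In the ordinary and twisted theories we use two more facts. First, for every even $t(z)$ that vanishes modulo the formal variables, the class $\sigma=\sum e_i\langle\!\langle e^i,1\rangle\!\rangle_t$ satisfies
$$W_t=W_\sigma,\qquad S(\sigma)I_t\alpha=[S(\sigma)\alpha]_+ .\tag{2}$$
Here $[\ ]_+$ keeps the nonnegative powers of $z$. Second, with background $\sigma$, a descendant insertion $\alpha(\psi)$ equals the ancestor insertion $[S(\sigma)\alpha]_+(\bar\psi)$. This holds for classes on $\overline M_{g,n}$. Consequently the ancestor potential at $\sigma$ is $\text{const}\cdot\widehat{S(\sigma)}\mathcal D$.

From now on, $S$ and the ancestor potential $Z$ without decoration refer to the equivariant theory of $X$ at $\tau$. The correlators of $Z$ lie in $A$ and vanish when the total $\bar\psi$-degree exceeds $3g-3+n$. By localization, each $(Q,\tau)$-coefficient of $S$ is rational in $z$. **We always expand it at $z=0$.**

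### 2.4. Quantum Riemann–Roch

Let
$$\Gamma=\sum_x\Big(\frac{x\log x-x}{z}-\frac12\log x+\sum_{n\ge1}\frac{\mathrm B_{2n}}{2n(2n-1)}\Big(\frac zx\Big)^{2n-1}\Big),$$
expanded in the nilpotent classes $\rho$. Here the $\mathrm B_{2n}$ are Bernoulli numbers. Put $b=\sum_x(w\lambda\log(w\lambda)-w\lambda)$, which is a scalar on each $F_j$, and put $\Delta=\exp(b/z-\Gamma)$. The theorem of Coates and Givental [CG] states that
$$\mathcal D^{tw}=\text{const}\cdot\widehat\Delta\prod_j\mathcal D_{F_j}.$$

Covariance applies to $\Delta$ in both directions, for the following reason. The theorem is proved for the twisting class $\exp\sum s_{w,k}\operatorname{ch}_k(R\pi_*f^*N_w)$, as a system of differential equations in formal parameters $s_{w,k}$. Each coefficient of a symmetry equation is polynomial in the $s_{w,k}$ and $e^{\pm s_{w,0}/2}$, so it specializes to the inverse Euler class. The same differential equations allow us to twist again by the inverse class.

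In genus zero, $\Delta$ maps tangent spaces of the untwisted cone to those of the twisted cone. That is,
$$S^{tw}(\sigma)\Delta=U\,S_F(\sigma'),\qquad \sigma'\equiv\sigma+u\pmod Q,\tag{3}$$
where $U$ is an invertible power series in $z$ and $u$ is the coefficient of $z^{-1}$ in $\log\Delta$. This Birkhoff factorization is computed order by order in $(Q,\sigma)$, so it specializes in the same way. The substitution of $\sigma'$ makes sense by the divisor equation and the dimension axiom, because $u$ has positive cohomological degree.

### 2.5. The shift operator

We quote [I2, Theorem 3.14 through Definition 3.17 and the discussion following it], replacing $z$ by $-z$. Put
$$(x)_w=\prod_{i=0}^{w-1}(x+iz)\quad(w>0),\qquad (x)_w=\prod_{i=w}^{-1}(x+iz)^{-1}\quad(w<0).$$
There are curve classes $d_j$ with the following property. Define $\mathbb S_{cl}$ on $H^*(F_j)$ by $Q^{d_j}\prod_x(x)_w\,e^{z\partial_\lambda}$. Then, in the frame $\{\phi_a\}$,
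$$\mathbb S:=S\,\mathbb S_{cl}\,S^{-1}=\mathbf s(z)e^{z\partial_\lambda},\qquad \mathbf s(z)\in\operatorname{End}(H)\otimes A[[z]].$$
The operator $\mathbb S$ commutes with the quantum connection. The operator $\mathbf s=\mathbf s(0)$ is quantum multiplication by an even class, the Seidel element. The inverse action gives a matrix $\mathbf s'$ over $A$ with
$$\mathbf s\,\mathbf s'=Q^d\tag{4}$$
for some class $d$. We write $\chi(y)=\det(y-\mathbf s)\in A[y]$.

## 3. Localization in all genera

**Proposition 1.** *There are an even class $\sigma\equiv\tau\pmod Q$ and an operator $R\in\operatorname{End}(H)\otimes B[[z]]$, with $R\equiv1\pmod Q$, such that*
$$S=R\,S^{tw}(\sigma),\qquad Z=\mathrm{const}\cdot\widehat R\,Z^{tw}(\sigma).$$

*Proof.* We use virtual localization [GP]. Call a component of a $T$-fixed stable map *moving* if it is not mapped into $F$. Such a component is rational and has at most two special points. Its cotangent lines at these points have nonzero weights.

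A node joining a moving component to a non-moving one therefore has a smoothing parameter of nonzero weight. It persists on the connected component of the fixed locus. By the normalization sequence, the localization contribution factors at this node, with gluing term $\eta^{-1}/(-\psi-\psi')$. A maximal connected non-moving subcurve contributes the twisted theory. We cut only at nodes of this kind, so we need no description of the space of orbits.

In $J^X_\tau+z$, $I^X_\tau\alpha$ and $W^X_\tau$, keep the initial terms $\tau$ and $\alpha$, and keep the contributions in which each displayed marking carrying $z$ or $z'$ lies on a moving component. Call the results $t(z)$, $r(z)\alpha$ and $e(z,z')$. They are power series in $z,z'$. Modulo $Q$ they equal $\tau$, $\alpha$ and $0$.

If such a marking lies on a non-moving component, cut out the maximal connected non-moving subcurve containing it. Summing over all cases gives
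$$J^X_\tau=J^{tw}_t,\qquad S^{-1}\alpha=I^{tw}_t(r\alpha),\qquad W^X_\tau=W^{tw}_t+(I^{tw}_t\otimes I^{tw}_t)e .$$
Take $\sigma$ as in (2). Put $S'=S^{tw}(\sigma)$ and $R^{-1}=S'S^{-1}$. Apply $S'$ to these three identities, using (1), (2) and $[zS'1]_+=z+\sigma$. We obtain
$$[S'r]_+=R^{-1},\qquad [S'(t-\sigma)]_+=z(1-R^{-1}1),$$
$$[(S'\otimes S')e]_+=\frac{\eta^{-1}-(R(z)^{-1}\otimes R(z')^{-1})\eta^{-1}}{z+z'}.\tag{5}$$
In particular $R$ is a power series in $z$, congruent to $1$ modulo $Q$.

Now consider a fixed map contributing to an $n$-point genus-$g$ ancestor correlator. Stabilize its domain with respect to these $n$ markings. This contracts every moving component. Call a maximal connected non-moving subcurve a *vertex* if it is not entirely contracted. The rest of the curve consists of rational trees, which meet the vertices along moving components. There are three kinds:

- trees attached once and carrying none of the $n$ markings;
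- trees attached once and carrying exactly one of them;
- trees attached twice and carrying none.

Together with the markings that lie directly on vertices, these contribute $t(\psi)$, $r(\psi)\alpha$ and $e(\psi,\psi')$, respectively. The vertices and the trees of the last two kinds form a stable graph. Conversely, any such data glue to a fixed map with these vertices. The correlator is thus a sum over stable graphs, weighted by inverse orders of automorphism groups, with twisted descendant classes at the vertices.

At each vertex write $t=\sigma+(t-\sigma)$, and convert descendants to ancestors with background $\sigma$. The leg, tail and edge insertions become the three expressions in (5). The tail insertion is divisible by $\bar\psi$. Hence, in its presence, the original ancestor classes agree with those for which the tail markings are remembered. The result is Givental's graph sum for $\widehat R Z^{tw}(\sigma)$. ∎

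## 4. Transporting the Virasoro operators

**Lemma 2.** *Pushing the curve classes of $F_j$ forward to $X$ does not change the statement $\mathrm{Vir}(F_j)$.*

*Proof.* Write $\mathcal D_{F_j}^{-1}\widehat l_k\mathcal D_{F_j}=\sum Q^\beta\Theta_\beta$. For $h\in H^{1,1}(F_j)$, the operator $h/z$ commutes with $l_k$. By the divisor equation, $\Theta_\beta$ modulo constants is therefore an eigenvector of the vector-field part of $\widehat{h/z}$, with eigenvalue $h\cdot\beta$ up to a universal sign. These eigenvalues separate the classes $\beta$. Only finitely many effective $\beta$ have a given push-forward, and the sum of their $\Theta_\beta$ is constant only if each term is. ∎

Let $\deg$ be the Hodge $p$-degree operator on equivariant cohomology, with $\deg\lambda=1$. On $H^*(F)\otimes\mathbb F((z))$ define
$$\mathsf L_{cl}=e^{-\Gamma}z\partial_\lambda e^{\Gamma}=z\partial_\lambda+z(\partial_\lambda\Gamma),\qquad \mathsf V_{cl}=e^{-\Gamma}zl_0^Fe^{\Gamma}=zl_0^F+z[l_0^F,\Gamma],$$
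$$\mathsf G_{cl}=z\partial_z+\tfrac12+\deg-\tfrac12\dim X+c_1^T(X)/z .$$
Since $(z\partial_z+\deg)\Gamma=\sum_x(x/z-\frac12)$, we have
$$\mathsf V_{cl}+\lambda\mathsf L_{cl}=z\mathsf G_{cl}.$$
Also $[\mathsf G_{cl},\mathbb S_{cl}]=0$. Indeed, on $F_j$ the term $z\partial_z+\deg$ contributes $m_j\mathbb S_{cl}$, and $c_1^T(X)/z$ contributes $-m_j\mathbb S_{cl}$.

Let $\mathsf L,\mathsf V,\mathsf G$ be the conjugates $S(\cdot)S^{-1}$ of these operators. Let $P_j$ be the conjugate of the projection onto $H^*(F_j)$. By Proposition 1, $P_j$ is a power series in $z$. Homogeneity of $S$ and the divisor equation give, in the frame $\{\phi_a\}$,
$$\mathsf G=z\partial_z+\lambda\partial_\lambda+\tfrac12+\mu+z^{-1}E\star,\qquad E=c_1^T(X)+\sum(1-\deg\phi_a)\tau^a\phi_a.\tag{6}$$
In the non-equivariant theory, the same computation gives $Sl_0S^{-1}$. The answer is (6) with $\lambda\partial_\lambda$ omitted and $\lambda=0$.

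**Proposition 3.**

1. *We have $\mathsf V=z\mathsf G-\lambda\mathsf L$. This operator commutes with $\nabla_a$ and $z^{-1}\mathsf L$. Each $z^{-1}\mathsf V^n$ is infinitesimally symplectic.*
2. *The operator $z^{-1}\mathsf L$ is a symmetry of $Z$.*
3. *$\mathrm{Vir}(F_j)$ holds if and only if $z^{-1}P_j\mathsf V^n$ is a symmetry of $Z$ for every $n\ge0$.*

*Proof.* Part 1 holds before conjugation. For the rest, note that
$$z^{-1}\mathsf L_{cl}=\Delta\partial_\lambda\Delta^{-1}+(\partial_\lambda b)/z,\qquad \mathsf V_{cl}=\Delta\,zl_0^F\,\Delta^{-1}-b.$$
The potential $\prod\mathcal D_{F_j}$ is independent of $\lambda$. Multiplication by $1/z$ on any one component is a symmetry of it, by the string equation. Shifting $zl_0^{F_j}$ by a scalar does not change the span of its powers. Now use Lemma 2 and apply covariance to $\Delta$, $S^{tw}(\sigma)$ and $R$ in turn. ∎

## 5. The logarithm of the shift operator

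So far $\mathsf L$ is defined only over $B$, where $\lambda$ cannot be set to zero. We now express it through $\mathbb S$, which is defined over $A$.

Let $A'$ be a commutative $A$-algebra to which $\partial_\lambda$ and the $\partial_a$ extend as commuting derivations. Then $\mathbb S$ acts on $H\otimes A'[[z]]$, with $e^{z\partial_\lambda}$ read as a Taylor series. For $f=\sum f_ky^k\in A'[y]$, put $f(\mathbb S)=\sum f_k\mathbb S^k$. With $\theta=y\partial_y$ we have
$$f(\mathbb S)g(\mathbb S)=\sum_{i\ge0}\frac{z^i}{i!}\big(\theta^if\cdot\partial_\lambda^ig\big)(\mathbb S).\tag{7}$$

**Lemma 4.** *If $\chi^{2n}$ divides $f$, then $f(\mathbb S)\equiv0\pmod{z^n}$.*

*Proof.* We use induction on $n$. Write $f=g\chi$. By (7),
$$f(\mathbb S)=g(\mathbb S)\chi(\mathbb S)-\sum_{i\ge1}\frac{z^i}{i!}(\theta^ig\cdot\partial_\lambda^i\chi)(\mathbb S).$$
The first term vanishes modulo $z^n$, by induction and the Cayley–Hamilton theorem. For $1\le i<n$, the polynomial $\theta^ig$ is divisible by $\chi^{2n-1-i}$, hence by $\chi^{2(n-i)}$. So the other terms vanish too. ∎

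Thus $f(\mathbb S)$ is defined for $f$ in the completion $A'[y]^\wedge=\varprojlim A'[y]/(\chi^n)$. The construction commutes with homomorphisms of differential $A$-algebras, and (7) remains true. It has the following properties.

**(a)** $[\nabla_a,f(\mathbb S)]=(\partial_af)(\mathbb S)$ and $[\mathsf G,f(\mathbb S)]=\lambda(\partial_\lambda f)(\mathbb S)$.

**(b)** If $\theta f=1$, then $f(\mathbb S)-z\partial_\lambda$ is $A'[[z]]$-linear and equals $f(\mathbf s)$ at $z=0$. This follows by taking $g\in A'$ in (7).

**(c)** If $A'$ is a field containing the roots $s$ of $\chi$, then $A'[y]^\wedge=\prod_sA'[[y-s]]$. Its idempotents $\varepsilon_s$ give linear projectors $\Pi_s=\varepsilon_s(\mathbb S)$. These commute with $\nabla_a$, $\mathsf G$ and every $f(\mathbb S)$. At $z=0$ they are the generalized eigenprojectors of $\mathbf s$.

Next we locate the roots. Let $\mathbb K$ be an algebraic closure of $\operatorname{Frac}B$. Choose a real ample class $\omega$ that separates curve classes. Extend the $Q$-adic valuation given by $Q^\beta\mapsto\omega\cdot\beta$ to $\mathbb K$. Since $P_j$ commutes with $\mathbb S$, there is a corresponding factorization $\chi=\prod\chi_j$ over $B$. On $F_j$ put
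$$c_j=\prod_x(w\lambda)^w\in\mathbb C^*\lambda^{m_j},\qquad a_j=\sum_xw\log(w\lambda).$$

**Lemma 5.** *Let $p_j$ be a point of $F_j$. Every root of $\chi_j$ has leading term*
$$Q^{d_j}\,c_j\exp\big(-\partial_\lambda(\tau|_{p_j})\big).$$
*The polynomials $\chi_j$ are pairwise coprime.*

*Proof.* On the image of $P_j$, the operator $Q^{-d_j}\mathbb S$ is defined over $B$. Since $S\equiv e^{\tau/z}\pmod Q$, its value at $Q=z=0$ is multiplication by $\exp(-\partial_\lambda(\tau|_{F_j}))\prod x^w$. This has the single eigenvalue stated.

For $j\ne k$, the localization theorem gives a basis element with $\phi_a|_{p_j}\ne\phi_a|_{p_k}$. Both restrictions are multiples of the same positive power of $\lambda$. Their derivatives differ, so the leading terms differ. ∎

**Proposition 6.** *There is $\ell\in\mathbb K[y]^\wedge$ with $\theta\ell=1$ and $\partial_\lambda\ell=\partial_a\ell=0$ such that $\mathsf L=\ell(\mathbb S)$.*

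*Proof.* By Lemma 5, we may define $\ell$ separately at the roots of each $\chi_j$. Lemma 4 applies equally to the image of $P_j$ and the polynomial $\chi_j$. On this summand, divide $\mathbb S$, $\mathbb S_{cl}$ and $y$ by $Q^{d_j}$. The characteristic polynomial then becomes a power of $y-c_j$ modulo $(Q,\tau)$. Hence the Taylor polynomials $\ell_n$ of
$$\ell=a_j+\log(y/c_j)\in\mathbb F[[y-c_j]]$$
converge $(Q,\tau)$-adically modulo every power of that polynomial. The limit satisfies the stated differential equations, and $\ell_n(\mathbb S)\to\ell(\mathbb S)$ coefficientwise in $Q,\tau,z$.

The summands of $\Gamma$ are Stirling series. The functional equation of the Gamma function therefore gives, for $h\in H^*(F_j)\otimes\mathbb F((z))$ and $k\ge0$,
$$\mathbb S_{cl}^k\,h=e^{\Gamma(\lambda+kz)-\Gamma(\lambda)}h(\lambda+kz)=c_j^k\,p_h(k).$$
Each $z$-coefficient of $p_h(k)$ is a polynomial in $k$, because the exponent is $ka_j$ plus nilpotent terms plus $O(z)$. Moreover,
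$$p_h(0)=h,\qquad a_jh+p_h'(0)=\mathsf L_{cl}h .$$
Now $\ell_n(\mathbb S_{cl})h=(p_h(\theta)\ell_n)(c_j)$. Since $\ell(c_j)=a_j$ and $\theta\ell=1$, this converges $z$-adically to $a_jp_h(0)+p_h'(0)=\mathsf L_{cl}h$. Conjugation by $S$ preserves coefficientwise convergence, because each $(Q,\tau)$-coefficient of $S^{\pm1}$ has a pole of finite order in $z$. ∎

At a root $s$, we can write
$$\ell=\ell_s+\log(y/s),\qquad \ell_s\in\mathbb K,\qquad \partial\ell_s=\partial s/s\quad(\partial=\partial_\lambda,\partial_a).\tag{8}$$
Let $K'\subset\mathbb K$ be the splitting field of $\chi$ over $K$. Let $K''$ be the field generated over $K'$ by the $\ell_s$. It is a differential field, over which $\mathsf L$, $\mathsf V$ and $P_j=\sum_{\chi_j(s)=0}\Pi_s$ are defined. By (6) and (b),
$$\mathsf V=z^2\partial_z+V_0+zV_1+\cdots\tag{9}$$
for matrices $V_i$ over $K''$.

Each coefficient of a symmetry equation for $Z$ is a finite sum. Such equations can therefore be tested in any differential extension field.

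## 6. Proof of Theorem A

Let $k$ be an algebraic closure of $\operatorname{Frac}\mathbb C[[Q,\tau]]$, and put $O=k[[\lambda]]\supset A$. Let $\mathcal Q$ be the even equivariant quantum algebra over $O$. Thus $\mathcal Q/\lambda\mathcal Q=QH(X)\otimes k$.

**Proposition 7.** *There is a $\mathbb C$-algebra section $\iota:k\to O$ of reduction modulo $\lambda$ such that $\mathcal Q\cong(\mathcal Q/\lambda\mathcal Q)\otimes_{k,\iota}O$ as $O$-algebras.*

*Proof.* By (4), the roots $\nu\in k$ of $\chi|_{\lambda=0}$ are nonzero. Hensel's lemma and Weierstrass division identify $O[y]^\wedge$ with $\prod_\nu O[[y-\nu]]$. Define
$$f=(\log(y/\nu))_\nu\in O[y]^\wedge.\tag{10}$$
By (b), $f(\mathbb S)=z\partial_\lambda+M_0+zM_1+\cdots$, with all matrices defined over $O$.

Since $\mathbf s$ is a multiplication operator, we have $M_0=v\star$ and $(\partial_af)(\mathbf s)=v_a\star$ for some $v,v_a\in\mathcal Q$. The $z^0$-term of (a) reads
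$$\partial_a(v\star)+\partial_\lambda(\phi_a\star)+[M_1,\phi_a\star]=v_a\star .$$
Write $v=\sum v^c\phi_c$ and put $D=\partial_\lambda+\sum v^c\partial_c$. Using $\partial_a(\phi_c\star)=\partial_c(\phi_a\star)$, we obtain
$$[D+M_1,\phi_a\star]=(v_a-\partial_av)\star .$$
So the commutator with $D+M_1$ preserves the algebra of multiplication operators. It defines a derivation $\delta$ of $\mathcal Q$ that extends $D$, and $\delta\lambda=1$.

The map
$$\alpha\longmapsto\sum_{n\ge0}\frac{(-\lambda)^n}{n!}\delta^n\alpha$$
is a ring homomorphism. It kills $\lambda$ and is the identity modulo $\lambda$. It therefore gives compatible sections $\iota:k\to O$ and $\mathcal Q/\lambda\mathcal Q\to\mathcal Q$. The induced map $(\mathcal Q/\lambda\mathcal Q)\otimes_{k,\iota}O\to\mathcal Q$ is a map of finite free $O$-modules and an isomorphism modulo $\lambda$. Hence it is an isomorphism. ∎

We now compute the equivariant algebra over $B$. Proposition 1 and (3) give $S\Delta=R'S_F(\sigma')$, where $R'=RU$ is an invertible power series in $z$. Differentiate in $\tau^a$ and take the leading term in $z$:
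$$\phi_a\star=R'(0)\,\big((\partial_a\sigma')\star^F_{\sigma'}\big)\,R'(0)^{-1}.$$
The classes $\partial_a\sigma'\equiv\phi_a|_F\pmod Q$ form a basis of $H^{ev}(F)\otimes B$. So the even equivariant algebra over $B$ is isomorphic to the product of the even quantum algebras of the $F_j$, evaluated at $\sigma'$.

This evaluation is injective on coefficient rings. Indeed, the image of a nonzero series $\sum Q^\beta e^{\beta\cdot\tau}p_\beta(\tau)$ for $F_j$ has as its leading $Q$-coefficient a finite sum
$$\sum_\beta e^{\beta\cdot u}\,e^{\beta\cdot\tau|_{F_j}}\,p_\beta(\tau|_{F_j}+u),\qquad e^{\beta\cdot u}\in\mathbb C^*\lambda^{\mathbb Z}.$$
This is nonzero, because restriction to $F_j$ is surjective over $\mathbb F$ and distinct exponentials are independent over polynomials. We obtain embeddings $K_{F_j}\to\operatorname{Frac}B$.

Choose a field $\Omega$ containing both $\operatorname{Frac}B$ and $k((\lambda))$ over $K$, and embed $K_X$ in it through $\iota$. The two descriptions of the equivariant algebra over $\Omega$ give the required isomorphism. In characteristic zero, semisimplicity is preserved and reflected by field extension. This proves Theorem A. ∎

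## 7. Proof of Theorem B

**Lemma 8.** *There is a field $k'\supset k$, carrying the derivations $\partial_a$, and a differential embedding $K''\to k'((\lambda))$ over $K$ under which $\mathsf L$ has coefficients in $k'[[\lambda]]$.*

*Proof.* By Proposition 7, all geometric characters and idempotents of $\mathcal Q\otimes k((\lambda))$ are defined over $O$. So the roots of $\chi$ lie in $O^*$, and we may embed $K'$ in $k((\lambda))$ over $K$. This embedding respects derivations, since $K'/K$ is algebraic.

We first show that $\Pi_s=\sum\Pi^{(n)}z^n$ is defined over $O$. We know that $\Pi^{(0)}=\epsilon\star$ for an idempotent $\epsilon=\sum\epsilon^a\phi_a\in\mathcal Q$. Commutation with $\sum\epsilon^a\nabla_a$ gives
$$[\Pi^{(0)},\Pi^{(n+1)}]=\sum\epsilon^a\partial_a\Pi^{(n)}.$$
This expresses the off-diagonal blocks of $\Pi^{(n+1)}$, with respect to $\Pi^{(0)}$, through earlier terms. The equation $\Pi_s^2=\Pi_s$ does the same for the diagonal blocks. Neither step involves division, so the claim follows by induction.

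Next, take a differential field generated by $k((\lambda))$ and $K''$ over $K'$. One exists because, in characteristic zero, minimal primes of the tensor product are stable under derivations. In it, put
$$\gamma_s=\ell_s-\log\big(s/s|_{\lambda=0}\big),$$
where the last term is a power series in $\lambda$. By (8), $\partial_\lambda\gamma_s=0$ and $\partial_a\gamma_s\in k$.

Let $k'$ be generated over $k$ by the $\gamma_s$. A differential field is linearly disjoint, over its own constants, from the constants of any extension. Applied to $\partial_\lambda$, this shows that $k((\lambda))$ and $k'$ are linearly disjoint over $k$. Their compositum contains $K''$ and embeds differentially in $k'((\lambda))$. With $f$ as in (10), we have
$$\mathsf L=f(\mathbb S)+\sum_s\gamma_s\Pi_s,$$
and every term is regular at $\lambda=0$. ∎

We now work over $k'[[\lambda]]$. Since $\mathsf V=z\mathsf G-\lambda\mathsf L$, Lemma 8 and (6) show that $\mathsf V$ is regular at $\lambda=0$. Its value there is the non-equivariant operator $S\,zl_0^X\,S^{-1}$. Put
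$$\Theta_n=Z^{-1}\,\widehat{z^{-1}\mathsf V^n}\,Z,\qquad \Theta_n'=\Theta_n-\Theta_n|_{t=0}.$$
By non-equivariant covariance, $\mathrm{Vir}(X)$ holds exactly when every $\Theta_n'$ vanishes at $\lambda=0$. By the proof of Proposition 3, every $\Theta_n'$ vanishes identically exactly when every $l_k^F$ is a symmetry of $\prod\mathcal D_{F_j}$. The factors have separate variables, so this means that every $\mathrm{Vir}(F_j)$ holds. This proves the "if" direction.

For the converse, suppose $\Theta_n'$ vanishes at $\lambda=0$. By Proposition 3, $z^{-1}\mathsf L$ is a symmetry of $Z$ that commutes with $z^{-1}\mathsf V^n$. The two quantizations commute up to a constant. Applying their commutator to $Z$ gives
$$\partial_\lambda\Theta_n+\mathcal L\Theta_n=\text{const}.\tag{11}$$
Here $\mathcal L\Theta$ is a linear combination of terms
$$q\,\partial_q\Theta,\qquad \hbar\,\partial_q\partial_q\Theta,\qquad \hbar\,(\partial_q\log Z)\,\partial_q\Theta,$$
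with coefficients in $k'[[\lambda]]$ by Lemma 8. In particular $\mathcal L$ kills constants. By the bound on $\bar\psi$-degrees, each coefficient of (11) in $\hbar$ and $t$ is a finite sum.

Suppose $\lambda^i$ divides $\Theta_n'$, with $i\ge1$. By (11) it divides $\partial_\lambda\Theta_n'$, so $\lambda^{i+1}$ divides $\Theta_n'$. By induction $\Theta_n'=0$. This proves Theorem B. ∎

## 8. Proof of Theorem C

We continue with an arbitrary $\mathbb C^*$-action. Call a root $s$ of $\chi$ *good* if $z^{-1}\Pi_s\mathsf V^n$ is a symmetry of $Z$ for every $n\ge0$.

**Lemma 9.** *Galois conjugates over $K$ of a good root are good.*

*Proof.* By (8), $\Pi_s\mathsf V$ differs by a scalar multiple of $\Pi_s$ from
$$z\Pi_s\mathsf G-\lambda\big(\varepsilon_s\log(y/s)\big)(\mathbb S),$$
which is defined over $K'$. Goodness can be tested with this operator instead. An automorphism of $K'/K$ commutes with the derivations and fixes $Z$, $\mathsf G$ and $\mathbb S$. It therefore takes the equations for $s$ to those for its conjugate. ∎

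**Lemma 10.** *$\mathrm{Vir}(F_j)$ holds if and only if every root of $\chi_j$ is good.*

*Proof.* If all these roots are good, sum over them and apply Proposition 3.

For the converse, we first show that an eigenvalue of $V_0$ in (9) occurs on the image of only one $\Pi_s|_{z=0}$. The equation $[\nabla_a,\mathsf V]=0$ gives
$$[V_0,\phi_a\star]=0,\qquad \partial_aV_0=\phi_a\star+[\phi_a\star,V_1].$$
Let $\pi$ be the projector onto a joint generalized eigenspace of $V_0$ and the $\phi_a\star$, with eigenvalues $\xi$ and $\xi_a$. Multiply the second equation by $\pi$ and take the ordinary trace. Since $\partial_a\pi$ is off-diagonal with respect to $\pi$, the result is $\partial_a\xi=\xi_a$. Thus $\xi$ determines every $\xi_a$, and hence the eigenvalue of the Seidel element.

The operator $\mathsf V$ preserves the $z$-adic filtration and induces $V_0$ on each graded piece. By the Chinese remainder theorem, there are polynomials $p_i$ such that $p_i(\mathsf V)-\Pi_s$ raises $z$-adic order by at least $i$.

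Suppose $\mathrm{Vir}(F_j)$ holds and $\chi_j(s)=0$. The operators $z^{-1}P_jp_i(\mathsf V)\mathsf V^n$ are symmetries, and they converge to $z^{-1}\Pi_s\mathsf V^n$. The limit is infinitesimally symplectic. By the bound on $\bar\psi$-degrees, each coefficient of the symmetry equation stabilizes as $i\to\infty$. So the limit is a symmetry. ∎

For a root $s$ of $\chi_j$, put $m(s)=m_j$.

**Lemma 11.** *Every Galois orbit $\mathcal O$ of roots satisfies $\sum_{s\in\mathcal O}m(s)=0$.*

*Proof.* Let $m$ be this sum, and put $\zeta=\prod_{s\in\mathcal O}s\in K$. Since $\zeta$ is integral over $A$, there is a nonzero $c\in A$ with $c\zeta^i\in A$ for all $i\ge0$. By Lemma 5, the leading $Q$-coefficient of $\zeta$ is $\lambda^m$ times a unit of $\mathbb C[\lambda][[\tau]]$. So the leading coefficient of $c$ stays in this ring after multiplication by any power of $\lambda^m$. Hence $m\ge0$.

By (4), each $Q^d/s$ is also integral over $A$. The same argument gives $m\le0$. ∎

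Now let $Y'\subset Y$ have codimension $r\ge2$, and take
$$X=\mathrm{Bl}_{Y'\times\{0\}}(Y\times\mathbb P^1).$$
Let $T$ act on $\mathbb P^1$ with tangent weight $1$ at $0$. There are three fixed components:

| Component | Normal weights | Sum |
|---|---|---|
| $\mathrm{Bl}_{Y'}Y$, the proper transform of $Y\times\{0\}$ | $1$ | $1$ |
| $Y\times\{\infty\}$ | $-1$ | $-1$ |
| A copy of $Y'$ in the exceptional divisor | $1$ once, $-1$ with multiplicity $r$ | $1-r$ |

The first sum is positive and the other two are negative. By Lemma 11, every Galois orbit contains a root belonging to $\mathrm{Bl}_{Y'}Y$ and a root belonging to $Y$ or $Y'$. By Lemma 9, all roots of the first kind are good if and only if all roots of the second kind are good. Lemma 10 now proves Theorem C. ∎

## 9. Proof of Corollary D

1. By weak factorization [AKMW], birational smooth projective varieties are connected by blow-ups and blow-downs of smooth projective varieties along smooth centres. In dimension at most three, the nontrivial centres are points and curves. These satisfy $\mathrm{Vir}$ by Witten–Kontsevich and [OP], so Theorem C applies. Finally, $C\times\mathbb P^2$ has a torus action whose fixed locus is three copies of $C$, so Theorem B applies to it.

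2. Embed $Y$ in $\mathbb P^n$ with codimension at least two. Apply Theorem C to the rational variety $\mathrm{Bl}_Y\mathbb P^n$.

3. The connected components of the stack of $G$-bundles on a fixed curve $C$ are indexed by $\pi_1(G)$. Each therefore contains a bundle induced from a maximal torus. For such a bundle, the torus acts on $\mathcal E/P$ with fixed locus a disjoint union of copies of $C$, and Theorem B applies.

   By Leray–Hirsch, $H^*(\mathcal E/P)$ is generated by $H^*(C)$ and algebraic characteristic classes. Its Hodge grading is therefore locally constant in families of bundles on $C$. Gromov–Witten invariants and $c_1$ are also deformation invariant, so $\mathrm{Vir}$ holds throughout each component. ∎

## References

- [AKMW] D. Abramovich, K. Karu, K. Matsuki, J. Włodarczyk, *Torification and factorization of birational maps*, J. Amer. Math. Soc. 15 (2002).
- [CCH] D. Cheong, I. Choe, G. H. Hitching, *Counting maximal Lagrangian subbundles over an algebraic curve*, arXiv:1903.04238.
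- [CG] T. Coates, A. Givental, *Quantum Riemann–Roch, Lefschetz and Serre*, Ann. of Math. 165 (2007).
- [CGT] T. Coates, A. Givental, H.-H. Tseng, *Virasoro constraints for toric bundles*, Forum Math. Pi 12 (2024).
- [CMP] P.-E. Chaput, L. Manivel, N. Perrin, *Quantum cohomology of minuscule homogeneous spaces III*, Canad. J. Math. 62 (2010).
- [Ge] E. Getzler, *The Virasoro conjecture for Gromov–Witten invariants*, Contemp. Math. 241 (1999).
- [Gi1] A. Givental, *Gromov–Witten invariants and quantization of quadratic Hamiltonians*, Mosc. Math. J. 1 (2001).
- [Gi2] A. Givental, *Symplectic geometry of Frobenius structures*, in *Frobenius Manifolds*, Vieweg, 2004.
- [GP] T. Graber, R. Pandharipande, *Localization of virtual classes*, Invent. Math. 135 (1999).
- [I1] H. Iritani, *Convergence of quantum cohomology by quantum Lefschetz*, J. Reine Angew. Math. 610 (2007).
- [I2] H. Iritani, *Shift operators and toric mirror theorem*, Geom. Topol. 21 (2017), arXiv:1411.6840.
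- [I3] H. Iritani, *Quantum cohomology of blowups*, arXiv:2307.13555.
- [IK] H. Iritani, Y. Koto, *Quantum cohomology of projective bundles*, arXiv:2307.03696.
- [KM] M. Kontsevich, Yu. Manin, *Relations between the correlators of the topological sigma-model coupled to gravity*, Comm. Math. Phys. 196 (1998).
- [LLYZ] C. Li, Z. Liu, T. Y. Yu, C. Zhang, *Convergence and semisimplicity of big quantum cohomology of flag varieties*, arXiv:2610.28418.
- [Mi] T. Milanov, *Convergence of the big J-function of a GKM manifold*, arXiv:2611.23650.
- [N] *A note on Virasoro constraints for products*, arXiv:2603.22486.
- [O] OpenAI, *Virasoro constraints for projective complete intersections* (2026), as cited in arXiv:2611.30566.
- [OP] A. Okounkov, R. Pandharipande, *Virasoro constraints for target curves*, Invent. Math. 163 (2006).
- [PS] N. Perrin, M. Smirnov, *On the big quantum cohomology of coadjoint varieties*, arXiv:2112.12436.
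- [T1] C. Teleman, *The structure of 2D semi-simple field theories*, Invent. Math. 188 (2012).
- [T2] C. Teleman, *Gauge theory and mirror symmetry*, Proc. ICM 2014.
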